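\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\on}{\operatorname}
\newcommand{\ca}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mf{g}}
\newcommand{\X}{\ca{X}}
\newcommand{\E}{\ca{E}}
\newcommand{\F}{\ca{F}}
\newcommand{\sz}{\mathsf{s}}
\newcommand{\tz}{\mathsf{t}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\gr}{\on{gr}}
\newcommand{\rra}{\rightrightarrows}
\newcommand{\qu}{/\kern-.7ex/}
\renewcommand{\subset}{\subseteq}

\begin{document}

\title[Slices for holomorphic groupoids]{Slices for holomorphic groupoids, analytic stacks,\\ and semistable sheaves}
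\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Luna \'etale slice theorem for complex analytic stacks: every point with reductive stabilizer $H$ has an \'etale neighborhood $[W/H]$, where $W$ is a Stein space. The stack may be singular or non-reduced, and nothing is assumed about its other stabilizers. This is the holomorphic counterpart of the Weinstein--Zung linearization theorem for proper Lie groupoids, and it answers a question of Rydh. We then use it to construct the moduli space of semistable torsion-free sheaves on an arbitrary compact K\"ahler manifold, as a Hausdorff complex space.
\end{abstract}

\maketitle

\section{Introduction}
A Lie groupoid is linearizable at a fixed point if, near that point, it is the action groupoid of the isotropy representation. Weinstein \cite{wei} conjectured that proper groupoids have this property, and Zung \cite{zun} proved it. Meinrenken \cite[Section 4.4]{mei}, building on Crainic--Struchiner \cite{cs}, reduced the proof to one step: an Euler-like vector field becomes multiplicative when averaged against a Haar density, and it then determines the linearization.

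The groupoids of complex geometry lie outside the range of this argument. A typical example is the groupoid of isomorphisms between the fibers of a Kuranishi family. Its stabilizers are rarely compact, and its space of objects is singular, so that there may be no Euler-like vector field to average. In \emph{algebraic} geometry, the normal form is supplied by Alper--Hall--Rydh \cite{ahr}: a complex algebraic stack of finite type with affine stabilizers is \'etale locally a quotient stack, near any point with reductive stabilizer. Rydh asked whether complex \emph{analytic} stacks have the same local structure. The question is recorded by Doan \cite{doa2}, who studies it for the moduli stacks of compact complex manifolds. The other cases known to us rely on a group action given in advance \cite{hei,sno}, or on an elliptic equation describing the particular moduli problem \cite{bs,dn,doa1}.

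Our first result, Theorem \ref{th:slice}, answers the question in general. Let $x$ be a point of an analytic stack $\X$, with reductive stabilizer $H$. We construct a Stein $H$-space $W$ inside the tangent space at $x$, and an \'etale morphism
\[ [W/H]\to \X \]
taking $0$ to $x$ and inducing the identity on $H$. For an arbitrary stabilizer, each reductive subgroup $H$ gives a smooth morphism of this form. The main step is to extend a compact subgroup $K$ of the stabilizer to a group of local bisections. We write down an integral equation for maps from $K$ into a source fiber, which is invariant under translations by both $K$ and the groupoid. The implicit function theorem solves it uniquely up to translation, and uniqueness forces the solution to be multiplicative.

Our second result, Theorem \ref{th:moduli}, concerns semistable torsion-free sheaves on a compact K\"ahler manifold $X$. For projective $X$ with an ample class, their moduli space is that of Gieseker and Maruyama \cite{hl}, and Toda \cite{tod} has described it locally in terms of Ext-quivers. Greb--Toma \cite{gt} treated rank two sheaves on projective manifolds with a K\"ahler class. For non-projective $X$ there are moduli spaces of simple sheaves \cite{ko}, and Buchdahl--Schumacher \cite{bs} have constructed spaces of polystable vector bundles by gauge theory. To our knowledge, the general existence problem has remained open. We show that the S-equivalence classes form a Hausdorff complex space, modeled on $W\qu \on{Aut}(E)$ near a polystable sheaf $E$. We do not prove that its components are compact; that depends on a boundedness problem which we leave aside.

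\bigskip
{\bf Notation.}
Complex spaces are Hausdorff and may be non-reduced. A morphism is \emph{smooth} if it is locally a projection $S\times D\to S$, with $D$ open in some $\C^d$. A \emph{reductive} group $H$ is the complexification of a compact Lie group $K$, possibly disconnected, so that $H=\exp(i\mf{k})K$. Haar measure on $K$ has total mass $1$. Representations of $H$ carry a $K$-invariant Hermitian norm, and all balls are open and centered at $0$.

\section{Analytic groupoids near a fixed point}

\subsection{Minimal presentations}
An \emph{analytic stack} $\X$ is a stack on the category of complex spaces, with representable diagonal, which admits a smooth surjection $M\to\X$ from a complex space. Then $G=M\times_\X M\rra M$ is a groupoid in complex spaces, with smooth source and target maps $\sz,\tz$, and $\X=[M/G]$. The product $gg'$ is defined when $\sz(g)=\tz(g')$, and $1_m$ denotes the unit at $m$. The \emph{stabilizer} $G_x$ is the fiber of $(\tz,\sz)$ over $(x,x)$.

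Call the presentation \emph{minimal at $x$} if $G_x$ is an open subspace of the manifold $\sz^{-1}(x)$. In this case, the Zariski tangent space $V=T_xM$ is the tangent space of $\X$ at $x$, that is, the space of first order deformations of $x$. An element $g\in G_x$ acts on it by $T_g\tz\circ (T_g\sz)^{-1}$. We recall the standard reduction to this situation.

\begin{lemma}\label{lem:min}
The stabilizer $G_x$ is a complex Lie group, and some open substack containing $x$ has a presentation that is minimal at $x$.
\end{lemma}
\begin{proof}
The fibers of $\tz\colon \sz^{-1}(x)\to M$ are translates of $G_x$, so all their Zariski tangent spaces have the same dimension. After a local embedding of $M$ into $\C^n$, this map therefore has locally constant rank. Hence $G_x$ is a manifold, and a neighborhood of $1_x$ in $\sz^{-1}(x)$ submerses onto a submanifold of $M$.

Choose functions $y=(y_1,\ldots,y_r)$ near $x$ that restrict to coordinates on this submanifold, centered at $x$. Let $S$ be a small neighborhood of $x$ in $y^{-1}(0)$. The map $y\circ\tz$ is a submersion along the $\sz$-fibers at $1_m$ for all $m\in S$, and hence, by right translation, at every point of $\tz^{-1}(S)$. Thus $\sz\colon \tz^{-1}(S)\to M$ is smooth, which means that $S\to \X$ is smooth. The space $\sz^{-1}(x)\cap \tz^{-1}(S)$ coincides with $G_x$ near $1_x$, and by translation near all of $G_x$.
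\end{proof}

\subsection{Balanced families}
Fix a presentation that is minimal at $x$, and a holomorphic homomorphism $\rho\colon H\to G_x$ from a reductive group. Let $\g$ be the Lie algebra of $G_x$, and write $\Ad_h$ for $\Ad_{\rho(h)}$. We identify the germ $(M,x)$ with a subspace of $(V,0)$, by an embedding that induces the identity on tangent spaces.

The graph of $\rho$ is a closed Stein subspace of $H\times G$, so by Siu's theorem \cite{siu} it has a basis of Stein neighborhoods. By Cartan's Theorem B, there is a holomorphic $\g$-valued function $\theta$ on one of them with
\[ \theta(h,g)=\log\big(g\,\rho(h)^{-1}\big)\quad \text{for } g\in G_x. \]
Subtracting $\theta(1,1_{\sz(g)})$, we arrange that $\theta(1,1_m)=0$. The map
\[ (h,g)\mapsto \big(h,\sz(g),\theta(h,g)\big) \]
is a morphism of smooth spaces over $H\times M$. By minimality, it is a local isomorphism on the fibers, and hence a local isomorphism, at each point $(k,\rho(k))$ with $k\in K$. It is injective on the compact set of these points. It thus has an inverse $(h,m,\xi)\mapsto (h,\psi(h,m,\xi))$, defined near $K\times\{x\}\times\{0\}$. We have
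\[ \sz(\psi(h,m,\xi))=m,\qquad \psi(h,x,\xi)=\exp(\xi)\rho(h),\qquad \psi(1,m,0)=1_m. \]

To keep track of nilpotents, we use points with values in a local Artinian $\C$-algebra $R$, with maximal ideal $\mf{n}$. Let $m\in M(R)$ be supported at $x$. By a \emph{family over $m$} we mean a continuous map $\gamma\colon K\to G(R)$ such that $\gamma(k)$ is supported at $\rho(k)$, $\sz(\gamma(k))=m$, and $\gamma(1)=1_m$. Equivalently,
\[ \gamma(k)=\psi(k,m,u(k)),\qquad u\in C(K,\g\otimes\mf{n}),\quad u(1)=0. \]

\begin{definition}
The family $\gamma$ is \emph{balanced} if
\[ F_\gamma(k)=\Ad_k^{-1}\int_K \theta\big(kl^{-1},\,\gamma(k)\gamma(l)^{-1}\big)\,dl \]
does not depend on $k\in K$.
\end{definition}

\begin{lemma}\label{lem:bal}
There is a morphism $\sigma$ from a neighborhood of $K\times\{x\}$ in $H\times M$ to $G$, with $\sz(\sigma(h,m))=m$ and $\sigma(h,x)=\rho(h)$, that has the following property. For all $R$ and all $m\in M(R)$ supported at $x$, the map $k\mapsto\sigma(k,m)$ is the unique balanced family over $m$.
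\end{lemma}
\begin{proof}
Consider the holomorphic function
\[ \Phi(h,l,m,\xi,\eta)=\Ad_h^{-1}\,\theta\big(hl^{-1},\,\psi(h,m,\xi)\,\psi(l,m,\eta)^{-1}\big), \]
defined for $h,l$ near $K$ and $(m,\xi,\eta)$ near $(x,0,0)$. Since $K$ has a basis of Stein neighborhoods in $H$, we can extend $\Phi$ holomorphically so that $m$ ranges over a ball in $V$. At $m=x$,
\begin{equation}\label{eq:lin}
\Phi(h,l,x,\xi,\eta)=\Ad_h^{-1}\xi-\Ad_l^{-1}\eta+\ldots,
\end{equation}
where the omitted terms have order at least two in $(\xi,\eta)$. The formula
\[ F(m,u)(k)=\int_K\Phi\big(k,l,m,u(k),u(l)\big)\,dl \]
defines a holomorphic map from a neighborhood of the origin in $V\times C(K,\g)$ to the Banach space $C(K,\g)$, vanishing at the origin. By \eqref{eq:lin}, its derivative in $u$ at the origin induces the map
\begin{equation}\label{eq:der}
\{u\in C(K,\g)\,|\ u(1)=0\}\to C(K,\g)/\g,\qquad u\mapsto \big(k\mapsto \Ad_k^{-1}u(k)\big),
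\end{equation}
where we divide by the constant functions. This is an isomorphism. The implicit function theorem gives a holomorphic map $m\mapsto u_m$ on a ball in $V$, with $u_x=0$ and $u_m(1)=0$, such that $F(m,u_m)$ is a constant $c(m)\in\g$.

Next, consider the finite-dimensional equation for $\xi\in\g$,
\[ \int_K\Phi\big(h,l,m,\xi,u_m(l)\big)\,dl=c(m). \]
By \eqref{eq:lin} it has a unique small solution $\xi(h,m)$, which is holomorphic near $K\times\{x\}$. Uniqueness gives $\xi(h,x)=0$, and $\xi(k,m)=u_m(k)$ for $k\in K$. Put
\[ \sigma(h,m)=\psi\big(h,m,\xi(h,m)\big). \]
Evaluating the identity $F(m,u_m)=c(m)$ at an $R$-valued point of $M$ shows that $\sigma(\cdot,m)$ is balanced.

Finally, let $u,u'$ define balanced families over $m\in M(R)$, and suppose $u\equiv u'$ modulo $\mf{n}^j$ for some $j\ge 1$. Modulo $\mf{n}^{j+1}$ and constants, $F(m,u)-F(m,u')$ is the image of $u-u'$ under \eqref{eq:der}. Hence $u\equiv u'$ modulo $\mf{n}^{j+1}$, and by induction $u=u'$.
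\end{proof}

\subsection{Multiplicativity}
Write $h\cdot m=\tz(\sigma(h,m))$.

\begin{proposition}\label{prop:mult}
On a neighborhood of $K\times K\times\{x\}$ in $H\times H\times M$,
\begin{equation}\label{eq:mult}
\sigma(h'h,m)=\sigma(h',h\cdot m)\,\sigma(h,m).
\end{equation}
\end{proposition}
\begin{proof}
Let $\gamma=\sigma(\cdot,m)$ be the balanced family over $m\in M(R)$, and let $h\in K$. Then $\gamma'(k)=\gamma(kh)\gamma(h)^{-1}$ is a family over $h\cdot m$. By the invariance of Haar measure,
\[ F_{\gamma'}(k)=\Ad_k^{-1}\int_K\theta\big(kl^{-1},\gamma(kh)\gamma(lh)^{-1}\big)\,dl=\Ad_h F_\gamma(kh). \]
So $\gamma'$ is balanced, and Lemma \ref{lem:bal} gives $\gamma'=\sigma(\cdot,h\cdot m)$. This proves \eqref{eq:mult} for $h,h'\in K$, on every infinitesimal neighborhood of $x$. Since $K\times K$ is totally real of maximal dimension in $H\times H$, the two sides of \eqref{eq:mult} agree to infinite order at each point of $K\times K\times\{x\}$. By Krull's intersection theorem, they agree as germs.
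\end{proof}

\begin{remark}
The same construction applies to $C^\infty$ Lie groupoids, with ordinary points in place of $R$-valued ones. For a proper groupoid and $K=G_x$, it recovers Zung's theorem. The integral $F_\gamma$ is modeled on the center of mass construction of Grove--Karcher--Ruh \cite{gkr}, which Zung iterates to produce a homomorphism from the groupoid \emph{to} $K$. Our homomorphism goes the other way, and so $K$ need not be the whole stabilizer.
\end{remark}

\section{The slice theorem}

\subsection{Saturated neighborhoods}
Let $V$ be a representation of $H$, with affine quotient $\pi\colon V\to V\qu H$. Each fiber of $\pi$ contains a unique closed orbit, and this orbit lies in the closure of all the others in the fiber. By a \emph{saturated Stein neighborhood} of $0$ we mean a set $O=\pi^{-1}(D)$, where $D$ is a Stein open neighborhood of $\pi(0)$. Such a set is Stein, since it embeds as a closed subspace of $V\times D$.

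\begin{lemma}\label{lem:sat}
For every ball $B\subset V$, the set $H\cdot B$ contains a saturated Stein neighborhood of $0$.
\end{lemma}
\begin{proof}
Otherwise there are $v_n\notin H\cdot B$ with $\pi(v_n)\to\pi(0)$. Replace $v_n$ by a shortest vector in its orbit closure; this vector still lies outside $B$. Let $v$ be a limit point of $v_n/|v_n|$. Every homogeneous invariant of positive degree vanishes at $v$, so $0\in\overline{Hv}$. But $|hv|\ge|v|=1$ for all $h\in H$.
\end{proof}

\subsection{Construction of the slice}
For a complex $H$-space $W$, a morphism $\varphi\colon [W/H]\to\X$ determines a morphism of groupoids
\begin{equation}\label{eq:sigma}
\sigma\colon H\ltimes W\to W\times_\X W.
\end{equation}
The morphism $\varphi$ is \emph{smooth} if $W\to\X$ is smooth. In that case it is \emph{\'etale} if \eqref{eq:sigma} is a local isomorphism, and an \emph{open embedding} if \eqref{eq:sigma} is an isomorphism.

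\begin{theorem}[Slice theorem]\label{th:slice}
Let $x$ be a point of an analytic stack $\X$, with stabilizer $G_x$ and tangent space $V$. Let $\rho\colon H\to G_x$ be a holomorphic homomorphism from a reductive group. Then there exist a saturated Stein neighborhood $O\subset V$ of $0$, an $H$-invariant closed complex subspace $W\subset O$ with $0\in W$ and $T_0W=V$, and a smooth morphism
\[ \varphi\colon [W/H]\to\X \]
that takes $0$ to $x$ and induces $\rho$ on stabilizers. If $\rho$ is an isomorphism, then $\varphi$ is \'etale. If $\X$ is nonsingular at $x$, then $W=O$.
\end{theorem}
\begin{proof}
Choose a presentation that is minimal at $x$, and let $\sigma$ be as in Lemma \ref{lem:bal}. By Proposition \ref{prop:mult}, the group $K$ acts on the germ $(M,x)$, and the induced action on $V$ is the one given by $\rho$. Following H.~Cartan, replace the embedding $j\colon (M,x)\to (V,0)$ by
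\[ m\mapsto\int_K k^{-1}j(k\cdot m)\,dk. \]
This is again an embedding tangent to the identity, and it is $K$-equivariant. Thus $h\cdot m=hm$ is the linear action for $h\in K$, and hence for all $h$ near $K$.

\smallskip
\emph{The space $W$.} The ideal $I\subset\ca{O}_{V,0}$ of $M$ is $K$-invariant. Let $\mf{m}$ be the maximal ideal of $\ca{O}_{V,0}$, and average a linear section of $I\to I/\mf{m}I$ over $K$. The average still takes values in $I=\bigcap_n (I+\mf{m}^n)$, and by Nakayama's lemma its image generates $I$. Hence $(M,x)$ is the zero space of a $K$-equivariant holomorphic map $f\colon B\to V'$, where $B\subset V$ is a ball and $V'$ is a finite-dimensional representation.

The homogeneous terms of $f$ are $H$-equivariant polynomials. Their sum converges locally uniformly on $B$, and therefore on each translate $hB$. So $f$ extends to an $H$-equivariant map on $H\cdot B$. Let $W\subset H\cdot B$ be its zero space. For small $B$, the space $M_B=W\cap B$ is an open neighborhood of $x$ in $M$, and $W=H\cdot M_B$.

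\smallskip
\emph{The morphism $\varphi$.} Let
\[ \Omega=\{(h,m)\in H\times M_B\,|\ hm\in B\} \]
be the restriction of $H\ltimes W$ to $M_B$, so that $[M_B/\Omega]=[W/H]$. Shrink $B$ until \eqref{eq:mult} and the identity $h\cdot m=hm$ hold for all $m\in M_B$ and all $h,h'$ in a fixed neighborhood of $K$. We will continue $\sigma$ analytically to $\Omega$, using the orbit convexity of balls as in Heinzner's work \cite{hei}.

For $m\in M_B$, put $\Omega_m=\{h\in H\,|\ hm\in B\}$. If $\exp(i\xi)k\in\Omega_m$, with $\xi\in\mf{k}$ and $k\in K$, then $\exp(i\tau\xi)k\in\Omega_m$ for $0\le\tau\le1$, because $|\exp(i\tau\xi)km|^2$ is a convex function of $\tau$. Hence $K$ is a deformation retract of $\Omega_m$.

Given $(h,m)\in\Omega$, choose a path in $\Omega_m$ from a point of $K$ to $h$, and a sufficiently fine subdivision $h_0,h_1,\ldots,h_n=h$ of this path. Consider the germ at $(h,m)$ of the morphism
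\begin{equation}\label{eq:chain}
(h',m')\mapsto \sigma(h'h_{n-1}^{-1},h_{n-1}m')\cdots\sigma(h_1h_0^{-1},h_0m')\,\sigma(h_0,m').
\end{equation}
By \eqref{eq:mult}, this germ is unchanged if we refine the subdivision, move an intermediate point slightly, or move $h_0$ slightly within $K$. It is therefore invariant under homotopies through paths from $K$ to $h$. Any two such paths are homotopic, since $K$ is a deformation retract. The same points $h_0,\ldots,h_{n-1}$ serve for all nearby $(h,m)$, so the germs \eqref{eq:chain} define a morphism $\sigma\colon\Omega\to G$.

This morphism preserves sources and targets; we check that it satisfies \eqref{eq:mult}. First let $h'=k\in K$. Compute $\sigma(kh,m)$ from the points $kh_0,\ldots,kh_n$, and apply the identity
\[ \sigma(k\delta k^{-1},km')\,\sigma(k,m')=\sigma(k,\delta m')\,\sigma(\delta,m') \]
to each increment $\delta=h_ih_{i-1}^{-1}$. This gives $\sigma(kh,m)=\sigma(k,hm)\sigma(h,m)$. For general $h'$, choose a path in $\Omega_{hm}$ from some $k\in K$ to $h'$. Its right translate by $h$ is a path in $\Omega_m$ from $kh$ to $h'h$, with the same increments. Appending it to the path just used for $kh$ gives \eqref{eq:mult}.

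Thus $\sigma$ is a groupoid morphism over $M_B\hookrightarrow M$, and it defines $\varphi\colon[W/H]\to\X$. Since $M_B\to\X$ is smooth and the translates of $M_B$ cover $W$, the morphism $\varphi$ is smooth.

Suppose $\rho$ is an isomorphism. For small $B$, the map $\sigma$ is then a local isomorphism on source fibers at all units of $\Omega$, and by right translation at all points of $\Omega$. Being a morphism of smooth spaces over $M$, it is a local isomorphism. By equivariance, so is \eqref{eq:sigma}.

If $\X$ is nonsingular at $x$, then $I=0$. To finish, use Lemma \ref{lem:sat} to choose $O\subset H\cdot B$, and replace $W$ by $W\cap O$.
\end{proof}

From now on, to \emph{shrink} $W$ means to intersect it with a smaller saturated Stein neighborhood. By Lemma \ref{lem:sat}, we can thereby arrange that every orbit in $W$ meets a given ball.

\subsection{Injectivity}
For $H=G_x$, the local isomorphism \eqref{eq:sigma} need not be injective, however much $W$ is shrunk.

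\begin{example}\label{ex:tate}
Let $G\rra M$ be the bundle of groups over the unit disk with fibers $\C^*/q^{\mathbb{Z}}$ for $q\neq0$, and $\C^*$ for $q=0$. At $x=0$, the morphism $\sigma$ is the quotient map $\C^*\times M\to G$. In the algebraic category, such degenerations of elliptic curves admit no \'etale quotient chart, and they are excluded by the hypothesis of affine stabilizers in \cite{ahr}.
\end{example}

\begin{proposition}
Suppose $H=G_x$, and that holomorphic functions separate points on every stabilizer of $\X$. Then \eqref{eq:sigma} is injective after shrinking $W$.
\end{proposition}
\begin{proof}
Let $N_m\subset H_m$ be the kernel of $\sigma$ on the stabilizer of $m\in W$. We must show that $N_m$ is trivial. The union of these kernels is a closed, conjugation invariant subset of $H\times W$. Since $\sigma$ is injective near $K\times\{0\}$, there are a neighborhood $U$ of $K$ and a ball $B$ with $N_m\cap U=\{1\}$ for $m\in W\cap B$. Shrink $W$ so that $W\subset H\cdot B$.

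Suppose first that $m$ is a shortest vector in a closed orbit. Then $m\in B$, and $H_m$ is the complexification of $K_m$ by Kempf--Ness \cite{kn}. Take a holomorphic function on $H_m$ that is right invariant under $N_m$. Its Fourier components for the left action of $K_m$ are regular functions with the same invariance. So the function is invariant under the Zariski closure of $N_m$. By hypothesis such functions separate the cosets of $N_m$, hence $N_m$ is Zariski closed. Being discrete, it is finite. Being finite and normal, it lies in $K_m\subset U$, and so it is trivial.

For general $m$, Kempf's theorem \cite{kem} gives a one-parameter subgroup $\lambda$ such that $m_0=\lim_{\tau\to0}\lambda(\tau)m$ has closed orbit, and $\lim_{\tau\to 0}\lambda(\tau)h\lambda(\tau)^{-1}$ exists for all $h\in H_m$. Translating by $H$, we may assume that $m_0$ is shortest in its orbit. For $h\in N_m$, the limit lies in $N_{m_0}=\{1\}$. Hence $\lambda(\tau)h\lambda(\tau)^{-1}\in N_{\lambda(\tau)m}\cap U=\{1\}$ for small $\tau$.
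\end{proof}

\section{Applications}

\subsection{Linearization of holomorphic Lie groupoids}
Let $G\rra M$ be a holomorphic Lie groupoid, and suppose $H=\sz^{-1}(x)=\tz^{-1}(x)$ is reductive. The linear approximation of $G$ along $H$ is $\nu(G,H)=H\ltimes T_xM$. The proof of Theorem \ref{th:slice} gives a groupoid morphism
\[ \nu(G,H)\supseteq\Omega\stackrel{\sigma}{\longrightarrow} G \]
which is a local biholomorphism, and which restricts to a tubular neighborhood embedding near $H$. It takes the Euler vector field to a germ of a \emph{holomorphic} multiplicative Euler-like vector field along $H$. Example \ref{ex:tate} shows that one cannot always have an embedding of an open subgroupoid, as one does in the proper case.

\begin{example}
If $G$ is a holomorphic symplectic groupoid, we can continue as in \cite[Section 4.5]{mei}. The radial homotopy operator on $\Omega$ gives a multiplicative primitive of $\sigma^*\omega$. The corresponding Liouville vector field is multiplicative and Euler-like. Its restriction $Z$ to the units is Euler-like at $x$, and satisfies $\ca{L}_Z\Pi=-\Pi$ for the Poisson structure $\Pi$. Hence $\Pi$ is linear in holomorphic coordinates that linearize $Z$.
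\end{example}

\subsection{Equivariant Kuranishi families}
Proper flat families of complex spaces form an analytic stack: semi-universal deformations exist \cite{dou,gra}, versality is an open condition \cite{bin}, and isomorphisms between families are representable \cite{pou}. Theorem \ref{th:slice} therefore has the following consequence.

\begin{theorem}
Let a reductive group $H$ act holomorphically on a compact complex space $X$. Then $X$ is the fiber, over a fixed point $0$, of an $H$-equivariant proper flat family over a Stein $H$-space. The family is semi-universal at $0$ and versal everywhere.
\end{theorem}

The formal version of this statement is due to Rim \cite{rim}. For compact complex manifolds, see Doan \cite{doa1}.

\section{Coherent sheaves}

\subsection{Families of sheaves}
Let $X$ be a compact complex space. A \emph{family} over $S$ is a coherent sheaf $\F$ on $S\times X$ that is flat over $S$. We use two known facts.
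\begin{enumerate}
\item[(i)] Every coherent sheaf on $X$ has a semi-universal deformation, and it is versal at all nearby points \cite{bin,st}.
\item[(ii)] For families $\F,\F'$ over $S$, the functor $T\mapsto\on{Hom}(\F_T,\F'_T)$ on spaces over $S$ is represented by a linear space $L\to S$ \cite{fle}. That is, $L$ is the analytic spectrum of the symmetric algebra of a coherent sheaf on $S$.
\end{enumerate}
The non-isomorphisms form a closed analytic subset of $L$. Indeed, by flatness they are the projection of the supports of the kernel and cokernel of the universal morphism. It follows from (i) and (ii) that the coherent sheaves on $X$ form an analytic stack $\on{Coh}(X)$. The stabilizer of $E$ is $\on{Aut}(E)$, acting by conjugation on the tangent space $\on{Ext}^1(E,E)$.

A subset of a complex space is \emph{constructible} if it is locally a finite union of differences of closed analytic sets. Let $\Delta$ be a small disk, with coordinate $\tau$.

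\begin{lemma}\label{lem:arc}
Let $\F,\F'$ be families of nonzero sheaves over $S$. Then $Z=\{s\,|\ \F_s\cong\F'_s\}$ is constructible. If $C\subset Z$ is constructible and $s\in\overline{C}$, there are an arc $c\colon(\Delta,0)\to(S,s)$ with $c(\tau)\in C$ for $\tau\ne0$, an integer $n\ge0$, and morphisms
\[ g\colon c^*\F\to c^*\F',\qquad g'\colon c^*\F'\to c^*\F \]
with $g'g=\tau^n$ and $gg'=\tau^n$.
\end{lemma}
\begin{proof}
The set $Z$ is the image of the complement of an analytic subset under the proper map $\mathbb{P}(L)\to S$. It is constructible by the Chevalley--Remmert theorem. The curve selection lemma gives $c$.

After shrinking $\Delta$, the linear space $c^*L$ is a vector bundle away from $0$, and every vector over a point $\tau_0\neq0$ extends to a section over $\Delta$. Choose a section $g$ that is an isomorphism at $\tau_0$. It is then an isomorphism outside a discrete set, so after shrinking $\Delta$ again it is one for all $\tau\ne0$. By flatness $g$ is injective, and its cokernel is annihilated by some $\tau^n$. Put $g'=\tau^ng^{-1}$.
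\end{proof}

\subsection{The local model}
For sheaves, the \'etale chart turns out to be an open embedding. The induction in the following proof is a version of Langton's elementary modifications \cite{lan}; it plays the role of S-completeness in \cite{ahh}.

\begin{proposition}\label{prop:open}
Let $E\neq0$ be a coherent sheaf on $X$ such that the algebra $A=\on{End}(E)$ is semisimple, and let $H=\on{Aut}(E)$. After shrinking $W\subset\on{Ext}^1(E,E)$, the morphism $[W/H]\to\on{Coh}(X)$ of Theorem \ref{th:slice} is an open embedding.
\end{proposition}
\begin{proof}
The morphism is given by a family $\E$ over $W$ with $\E_0=E$, together with isomorphisms $\sigma(h,m)\colon\E_m\to\E_{hm}$ such that $\sigma(h,0)=h$. Let $L\to W\times W$ be the linear space with fibers $\on{Hom}(\E_m,\E_{m'})$. The map $\sigma\colon H\times W\to L$ is a local isomorphism, so its image $\ca{R}$ is an open subgroupoid of the groupoid of isomorphisms in $L$. We have to show that $\sigma$ is injective and that $\ca{R}$ contains all isomorphisms.

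Since $W\times W$ is Stein, the identity map of $L_{(0,0)}=A$ extends to a fiberwise linear holomorphic map $a\colon L\to A$. After averaging over $K\times K$, it satisfies
\begin{equation}\label{eq:symbol}
a\big(\sigma(h',m')\circ g\circ\sigma(h,m)^{-1}\big)=h'\,a(g)\,h^{-1}
\end{equation}
for $h,h'\in K$, and hence for $h,h'\in H$. We call $a(g)$ the \emph{symbol} of $g$. By Nakayama's lemma, $a$ embeds $L$ as a closed subspace of $W\times W\times A$ over a neighborhood of $(0,0)$. Also, $a(\on{id}_{\E_m})$ is invertible for $m$ near $0$. By \eqref{eq:symbol}, both statements hold everywhere once we shrink $W$. The formula $a(\sigma(h,m))=h\,a(\on{id}_{\E_m})$ now shows that $\sigma$ is injective.

Each group $\on{Aut}(\E_m)$ is Zariski open in a vector space, hence connected, hence contained in $\ca{R}$. It remains to show that the constructible set
\[ C=\{(m,m')\,|\ \E_m\cong\E_{m'},\ \ m'\notin Hm\} \]
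does not have $(0,0)$ in its closure; it will then be empty after shrinking $W$. By Lemma \ref{lem:arc}, this follows from the next claim.

\smallskip
\emph{Claim. Let $m(\tau),m'(\tau)$ be arcs in $W$ with $m(0)=m'(0)=0$. Let $g\colon\E_m\to\E_{m'}$ and $g'\colon\E_{m'}\to\E_m$ be morphisms over $\Delta$ with $g'g=\tau^n$ and $gg'=\tau^n$. Then $m'(\tau)\in Hm(\tau)$ for small $\tau\neq0$.}
\smallskip

If $n=0$, then $g(0)\in H\subset\ca{R}$, and the claim holds because $\ca{R}$ is open. Let $n>0$, so that $g(0)g'(0)=0$ in $A$. Since $A$ is semisimple, there is an idempotent $e$ with $A\,g(0)=A(1-e)$. It satisfies
\begin{equation}\label{eq:idem}
g(0)\,e=0,\qquad (1-e)\,g'(0)=0.
\end{equation}
For $\tau\neq0$, put $\lambda=1-e+\tau e\in H$, and
\[ m_1=\lambda m,\qquad g_1=g\circ\sigma(\lambda,m)^{-1},\qquad g_1'=\tau^{-1}\sigma(\lambda,m)\circ g'. \]
The weights of $\lambda$ on $\on{Ext}^1(E,E)$ lie in $\{-1,0,1\}$, and $m(0)=0$. So $m_1$ extends holomorphically to $\tau=0$. Its value $z=m_1(0)$ satisfies $\pi(z)=\pi(0)$, and hence $z\in W$. By \eqref{eq:symbol}, the symbols of $g_1$ and $g_1'$ are
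\[ a(g)(1-e)+\tau^{-1}a(g)\,e,\qquad \tau^{-1}(1-e)\,a(g')+e\,a(g'). \]
By \eqref{eq:idem}, they are holomorphic at $0$. Since $L$ is closed in $W\times W\times A$, both $g_1$ and $g_1'$ extend over $\Delta$. Their compositions are $\tau^{n-1}$. The claim thus follows by induction, provided that $z=0$.

Let $J\subset A$ be the space of symbols of morphisms $\E_z\to E$. By \eqref{eq:symbol} it is stable under left multiplication by $H$, so it is a left ideal. It contains $b=a(g_1(0))$, which satisfies $b(1-e)=g(0)$. It also contains $e$, as the limit for $\tau\to0$ of the symbols $a(\on{id}_{\E_m})\,\tau\lambda^{-1}$ of the morphisms $\tau\,\sigma(\lambda,m)^{-1}\colon\E_{m_1}\to\E_m$. Hence $J$ contains $g(0)=b-be$, then $1-e$, and finally $1$.

So $(z,0,1)\in L$, and by \eqref{eq:symbol} we have $(hz,0,1)\in L$ for all $h\in H$. Since $0\in\overline{Hz}$, these points come arbitrarily close to $(0,0,1)=\on{id}_E$. One of them therefore lies in $\ca{R}$. This means that $0\in Hz$, that is, $z=0$.
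\end{proof}

\subsection{Application: semistable sheaves on K\"ahler manifolds}
Now let $X$ be a compact connected K\"ahler manifold, with K\"ahler class $\omega$. The Hilbert polynomial of a coherent sheaf is
\[ P_F(r)=\int_X\on{ch}(F)\,e^{r\omega}\,\on{td}(X). \]
It is additive, locally constant in families, and has positive leading coefficient for $F\neq 0$. A torsion-free sheaf $F\ne0$ is \emph{semistable} if $P_{F'}/\on{rk}F'\le P_F/\on{rk}F$ for $r\gg0$, for each proper nonzero subsheaf $F'$. It is \emph{stable} if these inequalities are strict.

The usual formal consequences \cite[Chapter 1]{hl} hold. For a fixed polynomial $p$, the semistable sheaves with $P_F=\on{rk}(F)\,p$, together with $0$, form an abelian subcategory $\ca{A}$ of finite length, closed under extensions. Its simple objects are the stable sheaves, and its semisimple objects are called \emph{polystable}. Let $\gr F$ be the direct sum of the Jordan--H\"older factors of $F$. Two sheaves are \emph{S-equivalent} if they have isomorphic $\gr$. The Rees construction gives a family over $\C$ with fiber $\gr F$ at $0$ and fiber $F$ elsewhere.

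We need two results of Toma \cite{tom}, the second of which extends work of Fujiki \cite{fuj}. Let $\F$ be a family over $S$.
\begin{enumerate}
\item[(iii)] The set of $s\in S$ for which $\F_s$ is semistable is open.
\item[(iv)] The relative Douady space of quotients of the sheaves $\F_s$ with a given Hilbert polynomial is proper over $S$.
\end{enumerate}
By (iii), the semistable sheaves with a given Hilbert polynomial form an open substack $\ca{M}\subset\on{Coh}(X)$.

We also recall the quotient of a space $W\subset O$ as in Theorem \ref{th:slice}. The set $\pi(W)$, with the quotient topology and the sheaf $(\pi_*\ca{O}_W)^H$, is a closed complex subspace of $\pi(O)$ \cite{rob,sno}. It is denoted $W\qu H$.

\begin{theorem}[Moduli of semistable sheaves]\label{th:moduli}
There are a Hausdorff complex space $Y$ and a morphism $q\colon\ca{M}\to Y$ with the following properties.
\begin{enumerate}
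\item[(a)] The map $q$ identifies the points of $Y$ with the S-equivalence classes.
\item[(b)] Over a neighborhood of the class of a polystable sheaf $E$, the morphism $q$ is isomorphic to $[W/H]\to W\qu H$. Here $H=\on{Aut}(E)$, and $W$ is an invariant closed subspace of a saturated Stein neighborhood of $0$ in $\on{Ext}^1(E,E)$.
\item[(c)] Every morphism from $\ca{M}$ to a complex space factors uniquely through $q$.
\end{enumerate}
\end{theorem}
\begin{proof}
As in \cite{ahh,gt}, the space is glued from local quotients. Let $E$ be polystable. Then $\on{End}(E)$ is semisimple, and Proposition \ref{prop:open} gives an open substack $\ca{U}_1=[W_1/H]\subset\ca{M}$ containing $E$, with family $\E$.

We first show that $\gr\E_m\in\ca{U}_1$ for all $m$ near $0$. If not, take a sequence $m_n\to0$ for which this fails, and choose Jordan--H\"older filtrations of the sheaves $\E_{m_n}$. Passing to a subsequence, we may assume that the ranks of the successive factors, and hence their Hilbert polynomials, do not depend on $n$. Apply (iv) to the top factors. Then apply it to the universal kernel over the Douady space, and so on, passing to a convergent subsequence each time. We obtain a space $S$, a convergent sequence $s_n\to s$, and families $\ca{Q}^i$ over $S$ with
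\[ \bigoplus_i\ca{Q}^i_{s_n}\cong\gr\E_{m_n}. \]
The sheaves $\ca{Q}^i_s$ are the successive quotients of a filtration of $E$. The terms of this filtration have Hilbert polynomials proportional to $P_E$, so they are subobjects in $\ca{A}$. As $E$ is semisimple, $\bigoplus_i\ca{Q}^i_s\cong E$. Since $\ca{U}_1$ is open, $\gr\E_{m_n}\in\ca{U}_1$ for large $n$, a contradiction.

We can therefore shrink $W_1$ to a space $W$ such that, for every $m\in W$, there is $m_0\in W_1$ with $\gr\E_m\cong\E_{m_0}$. The Rees family shows that $m_0\in\overline{Hm}$, and so $m_0\in W$. It also shows that an open substack containing $\gr F$ contains $F$. Hence $\ca{U}=[W/H]$ is a union of S-equivalence classes.

The orbit of $m_0$ is closed. Indeed, let $m_1\in\overline{Hm_0}$. By semicontinuity,
\[ \dim\on{Hom}(F,\E_{m_1})\ge\dim\on{Hom}(F,\E_{m_0}) \]
for every stable $F\in\ca{A}$. So the polystable sheaf $\E_{m_0}$ embeds into $\E_{m_1}$. The two have the same Hilbert polynomial, hence are isomorphic, and $m_1\in Hm_0$. It follows that the S-equivalence classes in $W$ are exactly the fibers of $W\to W\qu H$.

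Let $Y$ be the set of S-equivalence classes, with the quotient topology and the sheaf $q_*\ca{O}_{\ca{M}}$. We have shown that $q(\ca{U})$ is open, that its preimage is $\ca{U}$, and that it is isomorphic to $W\qu H$ as a ringed space. This proves (a) and (b). A morphism from $\ca{M}$ to a complex space is constant on S-equivalence classes, again by the Rees family. It thus descends to a continuous map on $Y$, and by the definition of $\ca{O}_Y$ to a unique morphism. This proves (c).

It remains to show that $Y$ is Hausdorff. Suppose the classes of polystable sheaves $E,E'$ have no disjoint neighborhoods, and let $\E,\E'$ be the families over their slices. By Lemma \ref{lem:sat}, there are sequences $m_n\to0$ and $m_n'\to0$ with $\E_{m_n}\cong\E'_{m_n'}$. Lemma \ref{lem:arc} gives families $\F\subset\F'$ over $\Delta$, with central fibers $E$ and $E'$, such that $\tau^k\F'\subset\F$ for some $k$. As sheaves on $X$, the quotients $\F/\tau^k\F$ and $\F'/\tau^k\F'$ are iterated extensions of $E$ and of $E'$, so they belong to $\ca{A}$. Hence so does the cokernel $Q=\F'/\F$ of the map between them. The snake lemma for multiplication by $\tau$ gives an exact sequence in $\ca{A}$,
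\[ 0\to\ker(\tau|_Q)\to E\to E'\to\on{coker}(\tau|_Q)\to0. \]
The kernel and cokernel of an endomorphism of $Q$ have the same Jordan--H\"older factors. The same is then true of $E$ and $E'$, and $E\cong E'$.
\end{proof}

\end{document}
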